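\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\covgon}{\operatorname{cov.gon}}
\newcommand{\hgon}{\operatorname{h.gon}}
\newcommand{\irr}{\operatorname{irr}}
\newcommand{\stabirr}{\operatorname{stab.irr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\prim}{\mathrm{prim}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
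\newcommand{\HH}{\mathbb H}
\newcommand{\VV}{\mathbb V}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}

\begin{document}

\title[Hodge gonality]{Hodge gonality: bounding the gonality of the varieties that carry a given Hodge structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\subsubsection*{Abstract} We show that a smooth projective variety whose cohomology contains the primitive cohomology of a very general hypersurface of the same dimension and of large degree cannot be covered by curves of small gonality. For surfaces our bound is linear in the degree, which is the correct order of growth. We prove the same for the cohomology of a very general abelian variety, in every weight.

\section*{Introduction}

The \textit{covering gonality} $\covgon(X)$ of a projective variety $X$ is the least gonality of an irreducible curve through a general point of $X$. A smooth hypersurface $X\subset\PP^{n+1}$ of degree $d\ge n+2$ has covering gonality at least $d-n$, see \cite{LP} and \cite{BDELU}. This bound comes from the geometry of the canonical map of $X$, and it says nothing about other varieties with the same periods. Here we ask whether large gonality is already forced by the Hodge structure of $X$.

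Two results point in this direction. The first concerns the genus. Voisin \cite[Theorem 3]{V04} proved that if $X$ is very general of degree $d\ge 2n-2+3h$, with $h\ge2$, then $H^n_\prim(X,\QQ)$ has no non-zero morphism to the cohomology of an $n$-fold swept out by curves of genus $h$. The same holds for $h=1$ when $d\ge 2n+2$. Her argument uses the fact that such curves have a bounded number of moduli, so it does not apply to curves of bounded gonality. The second concerns weight one. After work of Pirola \cite{Pirola} and Alzati--Pirola \cite{AP}, Voisin \cite{V18} answered a question of \cite{BDELU} by showing that a curve whose Jacobian contains a very general abelian variety of large dimension has large gonality, and Martin \cite{Martin} gave a linear bound. In weight $n\ge2$ the gonality problem has, to our knowledge, remained open. For instance, these results leave open the possibility that the transcendental cohomology of every surface is contained in that of a double plane.

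To state our answer, let $X$ be a smooth projective $n$-fold with $H^{n,0}(X)\neq0$. We define its \textit{Hodge gonality} to be
\[
\hgon(X):=\min\left\{\covgon(Y)\ \middle|\ \begin{aligned}&\text{$Y$ is a smooth projective $n$-fold, and some morphism}\\ &\text{$H^n(X,\QQ)\to H^n(Y,\QQ)$ is non-zero on $H^{n,0}(X)$}\end{aligned}\right\}.
\]
The morphisms in question are morphisms of Hodge structures, and they are not assumed to be algebraic. Clearly $\hgon(X)\le\covgon(X)$. If $\covgon(Y)<\hgon(X)$, then every correspondence between $X$ and $Y$, whatever its degree, kills the canonical forms of $X$.

Write $e=e(n)$ for the largest odd integer $\le n$. Our main result says that the Hodge gonality is unbounded in every dimension.

\begin{theoremalpha}\label{thmA}
For every $n\ge1$ there is a constant $c_n>0$ such that a very general hypersurface $X\subset\PP^{n+1}$ of degree $d\ge n+2$ satisfies
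\[
\hgon(X)\ge c_n\, d^{1/e}.
\]
For a very general surface $X\subset\PP^3$ of degree $d\ge 4$ one has
\[
\frac{d+19}{32}\le\hgon(X)\le d-2.
\]
\end{theoremalpha}

\noindent The upper bound is given by the tangent plane sections of $X$. In particular, the primitive cohomology of a very general surface of degree $d\ge46$ does not occur in any double plane, nor in any other surface covered by hyperelliptic curves.

The same method extends the theorem of \cite{V18} on abelian varieties to all weights.

\begin{theoremalpha}\label{thmB}
For every $n\ge1$ there is a constant $c'_n>0$ with the following property. Let $A$ be a very general principally polarized abelian variety of dimension $g\ge n$, and let $Y$ be a smooth projective $n$-fold with a non-zero morphism of Hodge structures $H^n_\prim(A,\QQ)\to H^n(Y,\QQ)$. Then
\[
\covgon(Y)\ge c'_n\, g^{1/e}.
\]
If $n=2$, then $\covgon(Y)\ge (g+23)/32$.
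\end{theoremalpha}

One can also let the dimension of $Y$ be arbitrary. Recall that $\irr(Y)$ is the least degree of a dominant rational map $Y\dashrightarrow\PP^{\dim Y}$, and that $\stabirr(Y)=\min_r\irr(Y\times\PP^r)$, see \cite{Bastianelli}.

\begin{corollaryalpha}\label{corC}
Let $X$ be as in Theorem \ref{thmA}. If $Y$ is a smooth projective variety of any dimension and $H^n_\prim(X,\QQ)$ is a Hodge substructure of $H^n(Y,\QQ)$, then
\[
\stabirr(Y)\ge\hgon(X)\ge c_n\, d^{1/e}.
\]
\end{corollaryalpha}

\noindent For $n\le2$, Theorem \ref{thmA} gives the order of growth of $\hgon(X)$. For $n\ge3$ we do not know whether the growth is linear in $d$.

The proofs start by putting $Y$ in a family. Along suitable directions of the base, some canonical forms of $Y$ extend to first order, and the extended forms can be multiplied. For $1$-forms this is the adjoint construction of Collino and Pirola \cite{CP}. It is the infinitesimal counterpart of the Pontryagin products used in \cite{V18}; see also \cite{CNP} and \cite{V26}. If $Y$ is covered by $k$-gonal curves, then a trace argument in the style of Mumford \cite{Mumford} forces the difference of two conjugate forms to be nilpotent, of order bounded in terms of $k$ and $n$. The new step is to show that this cannot happen when the Hodge structure varies enough: such a nilpotence would make a non-zero class in $H^n(\cO)$ vanish. We do this for tensor products of variations parametrized by complex balls, and reach hypersurfaces and abelian varieties by specialization.

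In \S\ref{sec1} we introduce these variations and give examples. In \S\ref{sec2} we construct the extended forms and study their powers, and in \S\ref{sec3} we bound the gonality for tensor products. The results stated above are proved in \S\ref{sec4}.

All varieties are complex and irreducible, and an \textit{$n$-fold} is a smooth projective variety of dimension $n$. A subset of a variety is \textit{meager} if it lies in a countable union of proper closed subvarieties.

\section{Preliminary remarks and examples}\label{sec1}

An $n$-fold $Y$ has $\covgon(Y)\le k$ if and only if it is dominated by an $n$-fold $Y'$ having a surjective morphism of degree $\le k$ to $\PP^1\times B$, for some $(n-1)$-fold $B$. We may assume that $Y'\to Y$ is a morphism, and then $H^n(Y,\QQ)\to H^n(Y',\QQ)$ is injective. So we are always free to replace $Y$ by $Y'$. In families we use the following notion.

\begin{definition}
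A \textit{$k$-gonal family} of $n$-folds over a smooth variety $U$ consists of smooth projective morphisms $\pi:\mathcal Y\to U$ and $\mathcal B\to U$, with connected fibers of dimensions $n$ and $n-1$, and of a $U$-morphism $\mathcal Y\to\PP^1\times\mathcal B$ which is surjective of degree $\le k$ on every fiber.
\end{definition}

The Hodge structures to which we will specialize are built from the following ones.

\begin{definition}
Let $U$ be a smooth variety, $\HH$ a polarizable integral variation of Hodge structure of type $\{(1,0),(0,1)\}$ on $U$, and $\VV\subset\HH_\CC$ a complex subvariation. We call $(U,\HH,\VV)$ a \textit{ball variation of size} $m\ge1$ if, for every $u\in U$, one has $\dim V_u^{1,0}=m$ and $\dim V_u^{0,1}=1$, and the Higgs field (the differential of the period map)
\[
T_uU\to\Hom(V_u^{1,0},V_u^{0,1})
\]
is surjective.
\end{definition}

\begin{example}\label{excyclic}
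This is one of the families of Deligne and Mostow \cite{DM}. Let $N\ge4$, and let $U$ be the space of polynomials $f(x)$ of degree $N$ with distinct roots. Let $C_f$ be the smooth plane curve with affine equation $y^N=f(x)$, and let $\HH$ have fibers $H^1(C_f,\mathbb Z)$. If $R$ is the Jacobian ring of $f$, viewed as a binary form, then the Jacobian ring of $C_f$ is $R[y]/(y^{N-1})$. By Griffiths' residue theory \cite[Chapter 6]{Vbook}, one of the eigenspaces $\VV\subset\HH_\CC$ of the covering group $\mu_N$ has
\[
V_f^{1,0}\cong yR_{N-4},\qquad V_f^{0,1}\cong yR_{2N-4},
\]
and its Higgs field is multiplication by $R_N$, up to a non-zero constant. Now $\dim R_{N-4}=N-3$, and $R$ is Gorenstein with socle $R_{2N-4}$. So the pairing $R_N\times R_{N-4}\to R_{2N-4}$ is perfect, and we have a ball variation of size $N-3$.
\end{example}

\begin{example}\label{expicard}
Polarized abelian varieties of dimension $m+1$, with an action of $\mathbb Z[i]$ of signature $(m,1)$, are parametrized by the $m$-dimensional complex ball \cite[\S 9.6]{BL}. The ball is the period domain of one of the two eigenspaces of $i$ on $H^1$. A connected fine moduli space of such abelian varieties with level structure therefore carries a ball variation of size $m$.
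\end{example}

\subsection*{Set-Up}
Let $(U_l,\HH_l,\VV_l)$, for $1\le l\le n$, be ball variations of the same size $m$. On $U:=U_1\times\dots\times U_n$ consider
\[
\VV:=\VV_1\boxtimes\dots\boxtimes\VV_n\subset\HH_\CC,\qquad \HH:=\HH_1\boxtimes\dots\boxtimes\HH_n.
\]
We keep the same names for the pull-backs to a variety $U'$ \'etale over $U$.

Given a point of $U'$, write $V$ and $V_l$ for the fibers of $\VV$ and $\VV_l$ there, and put $W_l:=V_l^{1,0}$. Choose a generator of each $V_l^{0,1}$, and a subspace $T_l$ of the tangent space to $U_l$ which the Higgs field maps isomorphically onto $W_l^*$. We identify $T_l=W_l^*$, and we regard $T:=T_1\oplus\dots\oplus T_n$ as a space of tangent vectors to $U'$. Then
\begin{equation}\label{eqV}
V^{p,n-p}=\bigoplus_{J\subset\{1,\dots,n\},\ |J|=p}W_J,\qquad W_J:=\bigotimes_{l\in J}W_l.
\end{equation}
A vector of $T_l$ acts on $W_J$ by the contraction $W_J\to W_{J\setminus\{l\}}$ if $l\in J$, and by zero otherwise. Note that $V^{0,n}=W_\emptyset=\CC$.

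\begin{lemma}\label{leminj}
A morphism of complex variations of Hodge structure on $U'$ with source $\VV$ is either zero or injective.
\end{lemma}

\begin{proof}
The kernel is a subvariation, and so is its orthogonal complement for the polarization. Their fibers are complementary subspaces of $V$, both stable under $T$. It is therefore enough to see that every non-zero $T$-stable subspace contains $V^{0,n}$. Given $0\neq x\in V$, choose $J$ maximal such that the component of $x$ in $W_J$ is non-zero. Applying suitable vectors $\xi_l\in T_l$, one for each $l\in J$, sends this component to a non-zero element of $V^{0,n}$ and kills all the others.
\end{proof}

\section{Extended forms and their powers}\label{sec2}

In this section we work in the Set-Up. Let $\pi:\mathcal Z\to U'$ be a smooth projective family of $n$-folds, and let $Z$ be its fiber over the chosen point. Let $\cT\subset T_{\mathcal Z}|_Z$ be the inverse image of $T$, so that we have an exact sequence
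\[
0\to T_Z\to\cT\to T\otimes\cO_Z\to0.
\]
For a subspace $S\subset T$, we denote by $\cT(S)\subset\cT$ its inverse image. The projection of $\cT$ to $T_l\otimes\cO_Z$ is a section $\theta_l$ of $\cT^\vee\otimes W_l^*$. These sections define a complex of vector bundles $\cK$ on $Z$, in degrees $0,\dots,n$:
\[
\cK^p:=\bigoplus_{|J|=p}\textstyle\bigwedge^p\cT^\vee\otimes W_J^*,\qquad d\alpha:=\displaystyle\sum_{l\notin J}\theta_l\wedge\alpha\quad\text{for $\alpha$ in the $J$-th summand}.
\]
The $\theta_l$ vanish on $T_Z$. So, by (\ref{eqV}), restricting forms to $T_Z$ gives a map on hypercohomology
\begin{equation}\label{eqres}
\mathbf H^n(Z,\cK)\to\bigoplus_{p}\Hom\big(V^{p,n-p},H^{n-p}(Z,\Omega_Z^p)\big).
\end{equation}

\begin{lemma}\label{lemlift}
There are signs $\epsilon_0,\dots,\epsilon_n$ with the following property. If $\rho:\VV\to R^n\pi_*\CC$ is a morphism of complex variations, with Hodge components $\rho^p$ at the chosen point, then $(\epsilon_p\rho^p)_p$ is the image under \textnormal{(\ref{eqres})} of some $\gamma\in\mathbf H^n(Z,\cK)$.
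\end{lemma}

\noindent We then say that $\gamma$ \textit{lies over} $\rho$. The proof is Deligne's degeneration argument \cite{Deligne}. The degeneration with constant coefficients is also proved in \cite{V26}.

\begin{proof}
Consider the complex $\mathcal L=\bigwedge^\bullet\cT^\vee\otimes V^*$, with differential given by the same formula. It splits according to the difference between the exterior degree and $|J|$, and $\cK$ is the summand where this difference is zero. Filter $\mathcal L$ by the powers of the ideal generated by $T^*\subset\cT^\vee$. The differential is zero on the graded pieces, so we get a spectral sequence
\[
E_1^{i,j}=\textstyle\bigwedge^iT^*\otimes\Hom(V,H^j)\ \Longrightarrow\ \mathbf H^{i+j}(Z,\mathcal L),\qquad H^j:=\displaystyle\bigoplus_{p+q=j}H^q(Z,\Omega^p_Z).
\]
Up to signs depending only on the degrees, $d_1$ is the sum of two maps. One is composition with the Higgs field of $\VV$. The other is cup product with the Kodaira--Spencer class, which by Griffiths' theorem is the Higgs field of $R^j\pi_*\CC$; see \cite[Chapter 5]{Vbook}. As $\rho$ commutes with the Higgs fields, we can choose the signs recursively so that $(\epsilon_p\rho^p)_p\in E_1^{0,n}$ is a $d_1$-cycle.

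It remains to show that $d_r=0$ for $r\ge2$. A relatively ample class on $\mathcal Z$ gives a class $h\in H^1(Z,\cT^\vee)$. Cup product with $h$ acts on the spectral sequence, and on $E_1$ it is the Lefschetz operator of $Z$. Thus $h^j:E_r^{i,n-j}\to E_r^{i,n+j}$ is an isomorphism for $r=1$, hence for $r=2$. Suppose inductively that $E_r=E_2$. Then $E_r$ is spanned by the products of powers of $h$ with classes $x\in E_r^{i,n-j}$, $j\ge0$, such that $h^{j+1}x=0$. For such an $x$, the class $d_rx\in E_r^{i+r,n-j-r+1}$ is killed by $h^{j+1}$. But $h^{j+r-1}$ is injective on this group, and $r\ge2$. So $d_rx=0$.
\end{proof}

We extract two objects from a class $\gamma\in\mathbf H^n(Z,\cK)$, both linear in $\gamma$. The projection $\cK\to\cK^0=\cO_Z$ gives a class
\[
c(\gamma)\in H^n(Z,\cO_Z).
\]
At the other end of the complex, $\gamma$ gives a global section $\sigma$ of $\cK^n/d\cK^{n-1}$. Let $W_l'\subset W_l$ be subspaces, and set
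\[
W':=W_1'\otimes\dots\otimes W_n',\qquad P:=(W_1')^\perp\oplus\dots\oplus(W_n')^\perp\subset T.
\]
Take $a\in W'$. We lift $\sigma$ locally to $\cK^n$, pair it with $a$, and restrict the resulting form to $\cT(P)$. The outcome does not depend on the lift, because $\langle\theta_l,w\rangle$ vanishes on $\cT(P)$ for all $w\in W_l'$. This defines the \textit{extended form}
\[
\sigma_a\in H^0\big(Z,\textstyle\bigwedge^n\cT(P)^\vee\big).
\]
It is linear in $a$, and enlarging the $W_l'$ simply restricts it to a smaller bundle. If $\gamma$ lies over $\rho$, then
\begin{equation}\label{eqends}
c(\gamma)=\pm\rho^0(1),\qquad \sigma_a|_{T_Z}=\pm\rho^n(a).
\end{equation}
In particular $c(\gamma)\neq0$ whenever $\rho\neq0$, by Lemma \ref{leminj}.

The next proposition turns the global condition $c(\gamma)\ne0$ into a statement at a single point.

\begin{proposition}\label{propkey}
Assume $c(\gamma)\neq0$. Let $S_l\subset T_l$ and $W_l^\circ\subset W_l$ be subspaces such that no non-zero vector of $S_l$ annihilates $W_l^\circ$. Then the following holds for general $z\in Z$. For any subspaces $K_l\subset\cT(S_l)_z$ of dimension $n+1$, there are $v_l\in K_l$ and $b_l\in W_l^\circ$ such that
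\[
\langle\theta_l(v_l),b_l\rangle=0\ \text{ for all $l$},\qquad\text{and}\qquad\sigma_{b_1\otimes\dots\otimes b_n}(v_1,\dots,v_n)\neq0.
\]
\end{proposition}

\begin{proof}
Let $\mathbb G\to Z$ be the product of Grassmann bundles parametrizing the tuples $(z,K_1,\dots,K_n)$, and write $K_l$ also for the tautological bundles. Since $K_l$ has rank $n+1$, it is nowhere contained in $T_Z$. By the hypothesis on $S_l$, it follows that $\theta_l$ induces a section of $(K_l\otimes W_l^\circ)^\vee$ which vanishes \textit{nowhere} on $\mathbb G$. Let $Q_l$ be the quotient of this bundle by that section. The complex
\[
\mathcal M:=\bigotimes_{l=1}^n\Big[\cO_{\mathbb G}\xrightarrow{\ \theta_l\ }(K_l\otimes W_l^\circ)^\vee\Big],
\]
placed in degrees $0,\dots,n$, is then a resolution of the vector bundle $Q:=Q_1\otimes\dots\otimes Q_n$. It remains a resolution after any base change.

Evaluating the $J$-th summand of $\cK$ on vectors $v_l\in K_l$, $l\in J$, in increasing order, and on $\bigotimes_{l\in J}W_l^\circ$, gives a map from the pull-back of $\cK$ to $\mathcal M$. This is a map of complexes, because $\theta_l$ vanishes on $K_{l'}$ for $l'\neq l$. It is the identity in degree $0$. The image of $\gamma$ in $\mathbf H^n(\mathbb G,\mathcal M)=H^0(\mathbb G,Q)$ is the section $\bar\sigma$ induced by $\sigma$.

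Suppose that the zero locus of $\bar\sigma$ dominates $Z$. Then there is a smooth projective variety $Z'$ which maps to this locus and surjects onto $Z$. The pull-back of $\gamma$ to $\mathbf H^n(Z',\mathcal M)=H^0(Z',Q)$ is zero. Projecting to degree $0$, we see that $c(\gamma)$ vanishes in $H^n(Z',\cO_{Z'})$. This is absurd, since pull-back by a surjective morphism of smooth projective varieties is injective on cohomology. So for general $z$ the section $\bar\sigma$ has no zero above $z$.

Finally, the fiber of $Q_l^\vee$ is the kernel of $\theta_l$ on $K_l\otimes W_l^\circ$, and this kernel is spanned by the decomposable tensors $v\otimes b$ that it contains. Indeed a non-zero bilinear form is a squarefree polynomial, so any bilinear form vanishing on its zero set is a multiple of it. The non-vanishing of $\bar\sigma$ is therefore exactly the assertion.
\end{proof}

When $n$ is even we can take exterior powers of $\sigma_a$.

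\begin{proposition}\label{proppowers}
Assume that $n$ is even and $c(\gamma)\neq0$. Let $\nu\ge1$ satisfy
\begin{equation}\label{eqm}
m\ge2\nu-1+\binom{n\nu+n^2-n-1}{n-1}.
\end{equation}
Then $\sigma_a^{\,\nu}(z)\neq0$ for a general choice of $\nu$-dimensional subspaces $W_l'\subset W_l$, of $a\in W'$ and of $z\in Z$.
\end{proposition}

\begin{proof}
We prove the following statement by induction on $r$, for $0\le r\le\nu$.
\begin{itemize}
\item[$(*)_r$] There are subspaces $W_l'\subset W_l$ and $T_l'\subset(W_l')^\perp$, all of dimension $\le r$, and an element $a\in W'$, such that $\sigma_a^{\,r}$ is not identically zero on $\cT(T_1'\oplus\dots\oplus T_n')$.
\end{itemize}
This is enough. Indeed $m\ge2\nu$, so in $(*)_\nu$ we can enlarge each $W_l'$ to a $\nu$-dimensional subspace of $(T_l')^\perp$. The conclusion is then a non-empty open condition on an irreducible parameter space.

The statement $(*)_0$ is trivial. Assume $(*)_r$ with $r<\nu$. Put $W_l^\circ:=(T_l')^\perp$, and let $S_l$ be a complement to $T_l'$ in $(W_l')^\perp$. These subspaces satisfy the hypothesis of Proposition \ref{propkey}, and $\dim S_l\ge m-2r$. Fix a general $z\in Z$, and vectors $w_1,\dots,w_{nr}\in\cT(\bigoplus_l T_l')_z$ such that $\sigma_a^{\,r}(w_1,\dots,w_{nr})\neq0$.

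We now choose subspaces $K_l\subset\cT(S_l)_z$ of dimension $n+1$, for $l=1,\dots,n$ in turn, in such a way that
\begin{equation}\label{eqorth}
\iota_v\sigma_a\ \text{ vanishes on }\ \langle w_1,\dots,w_{nr}\rangle+K_1+\dots+K_{l-1},\quad\text{for all $v\in K_l$}.
\end{equation}
The space in (\ref{eqorth}) has dimension at most $nr+n^2-1$, so we are imposing at most $\binom{nr+n^2-1}{n-1}$ linear conditions on $v$. The choice is possible because, by (\ref{eqm}),
\[
\dim\cT(S_l)_z\ge n+m-2r\ge n+1+\binom{nr+n^2-1}{n-1}.
\]
Let $v_l\in K_l$ and $b_l\in W_l^\circ$ be given by Proposition \ref{propkey}, and set $b:=b_1\otimes\dots\otimes b_n$. The spaces
\[
W_l'':=W_l'+\CC b_l,\qquad T_l'':=T_l'+\CC\,\theta_l(v_l)
\]
have dimension $\le r+1$ and annihilate each other. So both $\sigma_a$ and $\sigma_b$ are defined on the tuple $(w,v):=(w_1,\dots,w_{nr},v_1,\dots,v_n)$. By (\ref{eqorth}), the form $\sigma_a$ vanishes on any $n$ members of this tuple that include some $v_l$. Therefore
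\[
(\sigma_a^{\,r}\wedge\sigma_b)(w,v)=\sigma_a^{\,r}(w)\cdot\sigma_b(v)\neq0.
\]
Up to the factor $r+1$, this is the linear coefficient of the polynomial $\lambda\mapsto\sigma_{a+\lambda b}^{\,r+1}(w,v)$. Hence $(*)_{r+1}$ holds with $W_l''$, $T_l''$ and $a+\lambda b$, for general $\lambda\in\CC$.
\end{proof}

\section{The gonality of a tensor product of ball variations}\label{sec3}

For $n$ even, define
\[
M(n,k):=4n(k-1)+1+\binom{n^2(2k-1)-1}{n-1}.
\]
This is the right hand side of (\ref{eqm}) for $\nu=2n(k-1)+1$. For $n$ odd, put $M(n,k):=M(n+1,k)$. In both cases $M(n,k)$ is a polynomial of degree $e$ in $k$, and $M(2,k)=16k-12$.

\begin{theorem}\label{thmtensor}
In the Set-Up, assume $m\ge M(n,k)$, and let $u\in U$ be very general. If $Y$ is an $n$-fold with $\covgon(Y)\le k$, then every morphism of Hodge structures $H_{u}\otimes\QQ\to H^n(Y,\QQ)$ vanishes on $V_u$ after complexification.
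\end{theorem}

\begin{proof}
Suppose that the set $\Sigma\subset U$ where the conclusion fails is not meager.

We may assume that $n$ is even. Indeed, if $n$ is odd, we add one more factor $U_{n+1}$, taken from Example \ref{excyclic} with $N=m+3$. Since $\covgon(Y\times C_f)\le\covgon(Y)$, the conclusion for $n+1$ factors fails on $\Sigma\times U_{n+1}$, which is not meager.

By Proposition \ref{propspread} below, there are a variety $U'$ \'etale over $U$, a $k$-gonal family $\mathcal Y\to\PP^1\times\mathcal B$ over $U'$, and a morphism from $\HH$ to the $n$-th cohomology of its fibers which is non-zero on $\VV$. Take the Galois closure of $\mathcal Y\to\PP^1\times\mathcal B$ over the geometric generic point of $U'$, and resolve its singularities equivariantly. After a further \'etale base change, we get a smooth projective family of $n$-folds $\pi:\mathcal Z\to U'$ with surjective morphisms
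\[
\mathcal Z\to\mathcal Y\to\PP^1\times\mathcal B.
\]
A finite group $G$ acts on $\mathcal Z$ over $\PP^1\times\mathcal B$, transitively on the general fiber of each $Z_u\to\PP^1\times B_u$. The map $\mathcal Z\to\mathcal Y$ is invariant under a subgroup of index $\le k$. By pull-back we obtain a non-zero morphism $\rho_1:\VV\to R^n\pi_*\CC$, whose $G$-orbit $\{\rho_1,\dots,\rho_s\}$ has $s\le k$ elements.

Fix a point of $U'$, with fibers $Z$ and $B$, and use the notation of \S\ref{sec2}. The group $G$ acts on $\cT$ and on $\cK$, and it acts trivially on $T$ and on the $W_l$. By Lemma \ref{lemlift} there is a class $\gamma_1$ lying over $\rho_1$. After averaging, we may assume that it is fixed by the stabilizer of $\rho_1$. Its translates are then classes $\gamma_1,\dots,\gamma_s$, lying over $\rho_1,\dots,\rho_s$ and permuted by $G$. For $j\ge2$ the morphism $\rho_1-\rho_j$ is non-zero, so $c(\gamma_1-\gamma_j)\neq0$.

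Let $\nu:=2n(k-1)+1$. Choose general $\nu$-dimensional subspaces $W_l'\subset W_l$ and a general $a\in W'$. Write $\sigma_j$ for the extended form on $\cT(P)$ attached to $\gamma_j$ and $a$. By (\ref{eqends}), Lemma \ref{leminj} and Proposition \ref{proppowers}, at a general point $z\in Z$ we have
\begin{equation}\label{eqnonzero}
\sigma_1|_{T_zZ}\neq0,\qquad(\sigma_1-\sigma_j)^\nu\neq0\quad\text{for $2\le j\le s$}.
\end{equation}
Let $\Gamma$ be the fiber of $Z\to B$ through $z$. It is a smooth curve, possibly disconnected, and $\Gamma/G=\PP^1$. Let $t$ be a non-zero tangent vector to $\Gamma$ at $z$.

\subsubsection*{Claim} For every $p\ge1$ one has $\iota_t(\sigma_1^{\,p}+\dots+\sigma_s^{\,p})=0$.

\medskip
Granting the claim, we reach a contradiction as follows. We compute in the even part of the exterior algebra of $\cT(P)_z^\vee$, which is a commutative ring. Choose a linear form $\tau$ with $\tau(t)=1$, and write
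\[
\sigma_j=\eta_j+\tau\wedge\iota_t\sigma_j,\qquad\text{so that }\iota_t\eta_j=0.
\]
The polynomial
\[
F(x):=(x-\eta_1)\prod_{j=2}^s(x-\eta_j)^2
\]
has its coefficients in the subring $\ker\iota_t$. By the claim, $\sum_jF(\sigma_j)$ is killed by $\iota_t$. Since $\tau\wedge\tau=0$, we have $F(\sigma_j)=0$ for $j\ge2$, and
\begin{equation}\label{eqproduct}
F(\sigma_1)=\tau\wedge\iota_t\sigma_1\wedge\prod_{j=2}^s(\sigma_1-\sigma_j)^2.
\end{equation}
A multiple of $\tau$ which is killed by $\iota_t$ is zero. So the product (\ref{eqproduct}) vanishes.

On the other hand $\tau\wedge\iota_t\sigma_1\neq0$, because it agrees with $\sigma_1$ on $T_zZ$. Multiply it by the remaining $2(s-1)$ factors of (\ref{eqproduct}), one at a time. Before each multiplication, the form obtained so far has degree at most $2n(s-1)\le\nu-1$. By (\ref{eqnonzero}) and Lemma \ref{lemexterior} below, it stays non-zero at each step. This is the contradiction.

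It remains to prove the claim. Let $b\in B$ be the image of $z$, and let $E\subset T_b\mathcal B$ be the inverse image of $P$. Since $b$ is a regular value of $Z\to B$, there is a $G$-equivariant exact sequence
\[
0\to T_\Gamma\to\cT(P)|_\Gamma\to E\otimes\cO_\Gamma\to0,
\]
where $G$ acts trivially on $E$. Contraction with $T_\Gamma$ gives an equivariant map
\[
\textstyle\bigwedge^{np}\cT(P)^\vee|_\Gamma\to\Omega^1_\Gamma\otimes\bigwedge^{np-1}E^*.
\]
The section $\sum_j\sigma_j^{\,p}$ is $G$-invariant, and $H^0(\Gamma,\Omega^1_\Gamma)^G=H^0(\PP^1,\Omega^1_{\PP^1})=0$. So its image is zero.
\end{proof}

\begin{lemma}\label{lemexterior}
Let $x$ be an even element of an exterior algebra, and $y$ a non-zero element of degree $D$. If $x\wedge y=0$, then $x^{D+1}=0$.
\end{lemma}

\begin{proof}
Suppose that $x^j\wedge y'=0$ for some $j\ge1$ and some $y'$. Contracting with a vector $v$ gives
\[
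j\,x^{j-1}\wedge\iota_vx\wedge y'+x^j\wedge\iota_vy'=0,
\]
and multiplying by $x$ gives $x^{j+1}\wedge\iota_vy'=0$. Starting from $x\wedge y=0$, apply this to vectors $v_1,\dots,v_D$ such that $y(v_1,\dots,v_D)=1$.
\end{proof}

\section{Hypersurfaces and abelian varieties}\label{sec4}

We now deduce the results of the Introduction from Theorem \ref{thmtensor}. We will use two facts on families, Propositions \ref{propspecial} and \ref{propspread}, whose proofs are postponed to the end of the section.

For a polarizable rational Hodge structure $H$ of weight $n$, let $H_\tr$ be the sum of the simple substructures having non-zero $(n,0)$-part. The functor $H\mapsto H_\tr$ is exact, by semisimplicity. Consider a projective semistable degeneration of $n$-folds whose central fiber has components $X_i$. Its limit mixed Hodge structure satisfies
\begin{equation}\label{eqlimit}
\big(\Gr^W_nH^n_{\lim}\big)_\tr\cong\bigoplus_iH^n(X_i,\QQ)_\tr.
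\end{equation}
This follows from the weight spectral sequence \cite[Chapter 11]{PS}. Apart from $\bigoplus_iH^n(X_i,\QQ)$, its $E_1$-terms of weight $n$ are the $n$-th cohomology groups of varieties of dimension $<n$, and twists of effective Hodge structures by $\QQ(-j)$ with $j>0$. None of these has an $(n,0)$-part.

\begin{proof}[Proof of Theorem \ref{thmA}]
Fix $k$, and suppose that the set of smooth hypersurfaces $X$ of degree $d$ with $\hgon(X)\le k$ is not meager. We will show that
\begin{equation}\label{eqgoal}
\lfloor d/n\rfloor-3<M(n,k).
\end{equation}
It follows that (\ref{eqgoal}) holds with $k=\hgon(X)$ for very general $X$. This gives the first assertion, as $M(n,k)$ has degree $e$ in $k$. For $n=2$ it gives $\lfloor d/2\rfloor\le16k-10$, that is $d\le32k-19$. Set $N:=\lfloor d/n\rfloor$. We may assume $N\ge4$, since otherwise (\ref{eqgoal}) is trivial.

By Proposition \ref{propspread}, over some variety $U'$ \'etale over the space of smooth hypersurfaces, the variation $H^n_\prim$ has a non-zero morphism to the cohomology of a $k$-gonal family. The Zariski closure of the monodromy group of $H^n_\prim$ contains the symplectic or the special orthogonal group \cite{Beauville}, so its subgroups of finite index act irreducibly. Hence this morphism is injective.

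Take any polynomials $f_1,\dots,f_n$ of degree $N$, each with distinct roots. Let $X_0\subset\PP^{n+1}$ be the irreducible hypersurface of degree $nN$ with affine equation
\[
y^N=f_1(x_1)f_2(x_2)\cdots f_n(x_n),
\]
and let $\widetilde X_0$ be a resolution of it. Adding $d-nN$ hyperplanes to $X_0$, we get a hypersurface of degree $d$. Choose a smooth pointed curve $(\Delta,0)$, and a map from $\Delta$ to the space of all hypersurfaces of degree $d$ which sends $0$ to this one and lifts to $U'$ over $\Delta\setminus\{0\}$. After a finite base change, the resulting family is birationally dominated by a projective semistable one \cite{KKMS}. Since $X_0$ is a component of multiplicity one, some component of the new central fiber is birational to it. By (\ref{eqlimit}), $H^n(\widetilde X_0,\QQ)_\tr$ is thus a summand of $\Gr_n^W$ of the limit of $H^n_\prim$. Proposition \ref{propspecial} now gives the following.
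\begin{itemize}
\item[$(\dagger)$] For every non-zero $\alpha\in H^{n,0}(\widetilde X_0)$, there are an $n$-fold $Y_0$ with $\covgon(Y_0)\le k$ and a morphism $H^n(\widetilde X_0,\QQ)_\tr\to H^n(Y_0,\QQ)$ which does not kill $\alpha$.
\end{itemize}

Consider the Set-Up in which all the factors are given by Example \ref{excyclic}, so that $m=N-3$, and let $u=(f_1,\dots,f_n)$. Setting $y=y_1\cdots y_n$ identifies $X_0$ birationally with the quotient of $C_{f_1}\times\dots\times C_{f_n}$ by the group
\[
\{(\zeta_1,\dots,\zeta_n)\in\mu_N^{\,n}\ |\ \zeta_1\cdots\zeta_n=1\}.
\]
So $H^n(\widetilde X_0,\QQ)_\tr$ is a direct summand of the cohomology of the product, and its $(n,0)$-part consists of all the invariant canonical forms. These include $V_u^{n,0}$, because $\mu_N$ acts on every $V_l$ through the same character. Restrict a projection onto this summand to the K\"unneth component $H_u\otimes\QQ$, and apply $(\dagger)$ to a non-zero $\alpha\in V_u^{n,0}$. We obtain a morphism $H_u\otimes\QQ\to H^n(Y_0,\QQ)$ which is non-zero on $V_u$, with $\covgon(Y_0)\le k$. Since $u$ was arbitrary, Theorem \ref{thmtensor} yields (\ref{eqgoal}).
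\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Work on the moduli space of principally polarized abelian varieties with a symplectic level $3$ structure. Suppose that, for a non-meager set of $A$, there is a $Y$ as in the statement with $\covgon(Y)\le k$. It is enough to prove that $m:=\lfloor g/n\rfloor-1$ satisfies $m<M(n,k)$. For $n=2$ this reads $g\le32k-23$. We may assume $m\ge1$.

The primitive part of $\bigwedge^nH^1(A,\QQ)$ is an irreducible representation of $\mathrm{Sp}_{2g}$. So, by Proposition \ref{propspread}, after an \'etale base change the variation $H^n_\prim$ embeds in the cohomology of a $k$-gonal family. Any point $A_0$ of the moduli space is the central point of a curve whose other points lift to this \'etale variety. The limit mixed Hodge structure along such a curve is $H^n_\prim(A_0,\QQ)$. By Proposition \ref{propspecial}, each non-zero class in $H^{n,0}(A_0)$ survives under some morphism from $H^n_\prim(A_0,\QQ)$ to the cohomology of an $n$-fold of covering gonality $\le k$.

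Now take the Set-Up in which all the factors are given by Example \ref{expicard}, and let $u=(A_1,\dots,A_n)$ be any point. Choose $A_0$ isogenous to $A_1\times\dots\times A_n\times A'$, where $A'$ has dimension $g-n(m+1)$. The K\"unneth inclusion, followed by the primitive projection, is a morphism $H_u\otimes\QQ\to H^n_\prim(A_0,\QQ)$ which is injective on $V_u^{n,0}$. So the conclusion of Theorem \ref{thmtensor} fails at every $u$, and $m<M(n,k)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
The hypothesis passes from $Y$ to $Y\times\PP^r$ and to blow-ups. So it suffices to bound the degree $k$ of a generically finite morphism $Y\to\PP^{\dim Y}$. Let $\alpha$ be a non-zero holomorphic $n$-form on $Y$ coming from $H^{n,0}(X)$; in particular $\dim Y\ge n$. By Bertini's theorem, the inverse image $Y'$ of a general $n$-plane is an $n$-fold, and $\covgon(Y')\le k$. The form $\alpha|_{Y'}$ is non-zero, since $Y'$ can be chosen tangent to a general $n$-dimensional subspace at a general point of $Y$. Hence $\hgon(X)\le k$.
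\end{proof}

We end with the two facts on families. The way gonality is specialized in the first one is borrowed from Chen and Stapleton \cite{CS}.

\begin{proposition}\label{propspecial}
Let $(\Delta,0)$ be a smooth pointed curve, and let $\pi:\mathcal Y\to\Delta\setminus\{0\}$ be a $k$-gonal family of $n$-folds. Let $\HH\subset R^n\pi_*\QQ$ be a subvariation of Hodge structure, with limit $H_{\lim}$ at $0$. For every non-zero class $\alpha$ of type $(n,0)$ in the complexification of $\Gr^W_nH_{\lim}$, there are an $n$-fold $Y_0$ with $\covgon(Y_0)\le k$ and a morphism $\Gr^W_nH_{\lim}\to H^n(Y_0,\QQ)$ which does not kill $\alpha$.
\end{proposition}

\begin{proof}
A finite base change does not affect $\Gr^W_nH_{\lim}$, so we may assume that $\mathcal Y$ has a projective semistable model over $\Delta$. Morphisms of mixed Hodge structures are strict, so $\Gr^W_nH_{\lim}$ injects into $\Gr^W_n$ of the limit of $R^n\pi_*\QQ$. In view of (\ref{eqlimit}), it is enough to show that every component $Y_0$ of the central fiber has $\covgon(Y_0)\le k$.

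The divisor $Y_0$ defines a discrete valuation of $\CC(\mathcal Y)$. Restrict it to the subfield $\CC(\PP^1\times\mathcal B)$. The residue field of the restriction has index $\le k$ in $\CC(Y_0)$, so it has transcendence degree $n$. The restriction is therefore the valuation of a component $D$ of the central fiber of some normal projective model of $\PP^1\times\mathcal B$ over $\Delta$. By Matsusaka's theorem \cite[Theorem IV.1.6]{Kollar}, all the components of the central fiber of such a degeneration of ruled varieties are ruled. Thus $Y_0$ has a dominant rational map of degree $\le k$ to the ruled variety $D$, and $\covgon(Y_0)\le k$.
\end{proof}

\begin{proposition}\label{propspread}
Let $\HH$ be a polarizable integral variation of Hodge structure of weight $n$ on a smooth variety $U$, and let $\VV\subset\HH_\CC$ be a local subsystem. Let $\Sigma$ be the set of $u\in U$ for which there are an $n$-fold $Y$ with $\covgon(Y)\le k$ and a morphism $H_u\otimes\QQ\to H^n(Y,\QQ)$ which is non-zero on $V_u$. If $\Sigma$ is not meager, then there are a variety $U'$ \'etale over $U$, a $k$-gonal family $\pi:\mathcal Y\to U'$, and a morphism of variations $\HH_\QQ\to R^n\pi_*\QQ$ on $U'$ which is non-zero on $\VV$.
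\end{proposition}

\begin{proof}
As explained in \S\ref{sec1}, we may assume that each $Y$ comes with a surjective morphism of degree $\le k$ to some $\PP^1\times B$. By the theory of Hilbert schemes, all such data occur as fibers of countably many $k$-gonal families, over smooth varieties $M_i$. After scaling, we may also assume that the morphisms of Hodge structures are integral.

We use the theorem of Cattani, Deligne and Kaplan \cite{CDK}: in a polarized integral variation of weight zero over a smooth variety, the locus of integral Hodge classes of bounded norm is algebraic and finite over the base. Thus the triples $(u,x,\rho)$, where $u\in U$, $x\in M_i$ and $\rho:H_u\to H^n(Y_x,\mathbb Z)/\text{torsion}$ is a morphism of Hodge structures, form a countable union of algebraic varieties. Stratify these into smooth varieties. On each stratum the tautological morphism is flat, so it vanishes on $\VV$ either everywhere or nowhere. The images of the strata of the second kind cover $\Sigma$, so one of them dominates $U$. Cutting it by general hyperplanes and shrinking gives $U'$.
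\end{proof}

\end{document}
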